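# Length Lower Bounds for Relaxed Locally Decodable Codes

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove that a binary code for $k$-bit messages, with a relaxed local decoder that makes $q$ probes and tolerates a constant fraction of errors, has length

$$n \ge \Omega\big(k^{1+c/q}\big),$$

where $c>0$ is an absolute constant. The code may be non-linear, and the decoder may be adaptive and have two-sided error. For constant $q$ this matches known constructions up to the value of $c$. Such a bound was previously known for linear codes. Ours holds uniformly in $q$, so codes of constant rate need $\Omega(\lg n)$ probes.

We also show that every $q$-probe property tester can be replaced by one that sees only $O(n^{1-c/q})$ random positions of its input, which is again optimal up to $c$. Both results come from guessing a few heavily probed cells, after which many runs of the algorithm probe disjoint cells.

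# 1 Introduction

A relaxed locally decodable code lets one recover any message bit by probing $q$ cells of the encoding. If the encoding is corrupted the decoder may give up, but it should rarely return the wrong bit. Ben-Sasson, Goldreich, Harsha, Sudan, and Vadhan [BGH+06] introduced these codes, and their optimal length has been in question since. For every large enough constant $q$ there are such codes of length

$$n = k^{1+O(1/q)}, \qquad (1)$$

see [BGH+06, AS21].

Gur and Lachish [GL21] showed that the exponent must exceed 1. The best lower bound we know of for general codes is $k^{1+1/O(q^2\lg^2 q)}$, by Dall'Agnol, Gur, and Lachish [DGL23]. Recently Goldberg, Gur, and Saraogi [GGS25] matched (1) for linear codes, whose decoders can be assumed non-adaptive and correct on all codewords [Gol24].

We match (1) with no assumption on the code or the decoder.

**Theorem 1.1** (Lower bound for relaxed decoding). *If $Enc:\{0,1\}^k\to\Sigma^n$ has a relaxed decoder that makes $q$ probes and tolerates $r\ge1$ errors, then*

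$$k\le A\cdot n\cdot r^{-c/q}\cdot\lg^2|\Sigma|,$$

*where $A,c>0$ are absolute constants.*

For $\Sigma=\{0,1\}$ and $r=\delta n$ this gives $n\ge\Omega(k^{1+c/q})$, with a hidden constant that depends only on $\delta$. In particular, $n=O(k)$ forces $q=\Omega(\lg n)$. The bound that follows from [DGL23] at constant rate is $\tilde\Omega(\sqrt{\lg n})$. To our knowledge $\Omega(\lg n)$ is new even for linear codes, and nothing larger is known even for ordinary locally decodable codes.

Our second result concerns *sample-based* testers [GR16]. Such a tester does not choose its probes. Each cell is shown to it independently with some probability, called its rate.

**Theorem 1.2** (Testing from samples). *If $\Pi\subseteq\Sigma^n$ has a $q$-probe tester for distance $r\ge1$, then it has a sample-based tester for distance $2r$ with rate at most*

$$A\cdot r^{-c/q}\cdot\lg|\Sigma|,$$

*where $A,c>0$ are absolute constants.*

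Fischer, Lachish, and Vasudev [FLV15] proved the first general statement of this kind, and [DGL23] obtained exponent $1/O(q^2\lg^2q)$ for adaptive testers. The exponent $\Theta(1/q)$ cannot be improved, as we recall in §4.

## 1.1 Techniques

Consider a $q$-probe algorithm and an input $x$. We are promised that either $x$ is accepted with probability at least $2/3$, or every string near $x$ is accepted with probability at most $1/3$. We show how to tell which from a sample $P$ of rate $p\approx n^{-c/q}$. For a code this means that one sample predicts every message bit, and so $k=O(pn)$, as in [KT00].

Imagine running the algorithm $\lambda$ times. The first time a cell is probed, we either *read* it or *guess* its value. Let $Z$ be the probability that all runs accept and few cells are guessed, reweighted by a factor $\mathbf 1[u\in P]/p$ for each cell $u$ that is read. Then $Z$ can be computed from the sample. We prove that

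$$\mathbb E[Z]\le0.4^\lambda\quad\text{in the rejecting case, for every scale }\lambda,\qquad(2)$$

$$Z\ge0.5^\lambda\quad\text{with high probability in the accepting case, for some scale }\lambda.\qquad(3)$$

**Inequality (2).** The reweighting factors have mean 1. A few guesses produce a string near $x$, so a run that makes no new guess accepts with probability at most $1/3$. This holds however we decide which cells to guess.

**Inequality (3).** Here we use the idea behind Viola's lower bound for prefix sums [Vio09]. One removes a set $B$ of cells so that the number of queries with disjoint remaining probes is much larger than $|B|$. The cells in $B$ can then be fixed cheaply, and the queries become independent.

For us $B$ consists of the cells that are probed on $x$ with probability above a threshold. To fit many disjoint runs inside a sparse sample, we need a gap below the threshold. Asking for a gap of $p^{q}$ next to each of the $q$ probed cells would give exponent $1/q^2$. It suffices instead that the $j$-th heaviest remaining cell of a run lies a factor of about $p^j$ below the threshold. By a covering argument, most thresholds have this property for most runs once $q\lg(1/p)\ll\lg n$. The outcomes in which we guess $B$ correctly and read everything else then contribute $0.6^\lambda$ to $Z$, times the probability of making those choices.

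**Finding $B$.** Because the algorithm is adaptive, $B$ depends on $x$, and we do not know it. Guessing its addresses would cost $\lg n$ bits per cell, which is too much for the $\Omega(\lg n)$ bound.

Instead we use a second sample to estimate how heavy each new cell is, and guess the cell with probability proportional to the estimate. The estimate treats the cells just probed by the current run as part of the sample. This makes it a likelihood ratio evaluated under its own planted distribution, and such a ratio is rarely small. The gap keeps it from being large on light cells. The resulting cost is $O(\lg|\Sigma|)$ bits per cell at the scale of the threshold.

**Comparison with earlier work.** Decompositions into a small kernel and nearly disjoint petals are also the basis of [FLV15, GL21, DGL23, GGS25], and guessing the kernel's contents comes from that line of work. Our graded gap is closely related to the way [GGS25] extract robust daisies. The planting identity is standard, and is used for the spread lemma in [MNSZ22]. The first-moment bound on disjoint occurrences is as in [ET90].

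The new ingredients are the statistic $Z$ and the rule for guessing. The former handles adaptivity and two-sided error without amplification or any knowledge of the kernel. The latter removes the logarithmic losses.

**Organization:** In §2 we describe the simulation and derive Theorem 1.1 from four lemmas, whose proofs are in §3. Testers are treated in §4, and §5 lists open problems.

# 2 Lower bound for relaxed decoding

**Definition 2.1** (Relaxed decoder). *A relaxed decoder for $Enc:\{0,1\}^k\to\Sigma^n$ with $q$ probes that tolerates $r$ errors is a randomized algorithm $Dec$ that, given $i\in[k]$, adaptively probes at most $q$ cells of a string $y\in\Sigma^n$ and outputs $0$, $1$, or $\bot$. For every $z\in\{0,1\}^k$ and $i\in[k]$ we require:*

1. *If $y=Enc(z)$ then $\Pr[Dec^y(i)=z_i]\ge2/3$.*
2. *If $y$ differs from $Enc(z)$ in at most $r$ cells then $\Pr[Dec^y(i)\in\{z_i,\bot\}]\ge2/3$.*

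**Theorem 1.1** (Lower bound for relaxed decoding). (Restated.) *If $Enc:\{0,1\}^k\to\Sigma^n$ has a relaxed decoder that makes $q$ probes and tolerates $r\ge1$ errors, then $k\le A\cdot n\cdot r^{-c/q}\cdot\lg^2|\Sigma|$.*

We derive this from a statement about arbitrary algorithms. A *$q$-probe algorithm* is a distribution $\mu$ over decision trees of depth at most $q$ on $\Sigma^n$, whose leaves accept or reject. We assume that no path probes a cell twice, and we consider only trees with $\mu(T)>0$. Let $Acc(y)$ be the probability of accepting $y$. Call $x$ *robustly rejected* if $Acc(y)\le1/3$ for every $y$ that differs from $x$ in at most $r$ cells. A *$p$-sample* is a subset of $[n]$ containing each cell independently with probability $p$.

Logarithms are in base 2, and $|\Sigma|\ge2$. Throughout we set

$$\epsilon:=10^{-4},\quad g:=\lg|\Sigma|,\quad\Lambda:=\lfloor\lg r\rfloor,\quad\Delta:=\left\lfloor\frac{\epsilon\Lambda}{17q}\right\rfloor,\quad p:=\min\left\{1,\frac{g\,2^{-\Delta}}{\epsilon^3}\right\}.$$

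With $c:=\epsilon/17$ we have $\Delta\ge(c/q)\lg r-2$, and hence

$$p\le4\epsilon^{-3}\cdot g\cdot r^{-c/q}.\qquad(4)$$

**Theorem 2.2** (Simulation). *For every $q$-probe algorithm there is a procedure that is given two independent $p$-samples $P,P'$ and the values of $x$ on $P\cup P'$, and behaves as follows. If $Acc(x)\ge2/3$, it accepts with probability at least $0.99$. If $x$ is robustly rejected, it rejects with probability at least $0.99$.*

If $p=1$ the procedure sees $x$ and computes $Acc(x)$. So assume $p<1$, which implies $\Delta\ge1$.

**The procedure.** For each $\beta\in[\Lambda]$ let $\lambda=\lambda_\beta:=\lceil g2^\beta/\epsilon\rceil$. Note that

$$g2^\beta\le\epsilon\lambda\le2g2^\beta.\qquad(5)$$

*Experiment $\beta$* draws $\lambda$ independent trees from $\mu$ and runs them one after another. A cell receives a value the first time it is probed, and keeps it. When $u$ is first probed, it is *guessed* with probability $\eta_u$ and receives a uniform symbol. Otherwise it is *read* and receives $x_u$. The experiment *succeeds* if all the trees accept and at most $2^\beta$ cells are guessed.

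To define $\eta_u$, let $G$ be the set of cells guessed so far, and let $V$ be the set of cells that the current tree has probed before $u$. Give the cells in $G\cup V$ their values in the experiment, and give the other cells in $P'$ their values in $x$. Set

$$\hat d(u):=\sum_T\mu(T)\,p^{-e(T)},\qquad\eta_u:=\min\{1/2,\ 2^\beta\hat d(u)\}.$$

The sum is over the trees that, on these values, reach a probe to $u$ after probing only cells in $G\cup V\cup P'$. The exponent $e(T)$ counts the cells outside $G$ that $T$ probes before $u$.

Finally let

$$Z_\beta:=\mathbb E\Big[\mathbf 1[\text{success}]\prod_{u\text{ read}}\frac{\mathbf 1[u\in P]}{p}\Big],$$

where the expectation is over the experiment, with $P$ and $P'$ fixed. Outcomes that read a cell outside $P$ contribute zero, so $Z_\beta$ is determined by $P$, $P'$, and the values of $x$ on $P\cup P'$. The procedure accepts if $Z_\beta\ge2^{-\lambda_\beta}$ for some $\beta\in[\Lambda]$.

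The analysis uses four lemmas. The first handles rejection.

**Lemma 2.3** (Rejection). *If $x$ is robustly rejected then, for every $\beta$ and $P'$, Experiment $\beta$ succeeds with probability at most $0.4^\lambda$.*

For the other three, fix $x$ with $Acc(x)\ge2/3$. Let $Q(T)$ be the set of cells that $T$ probes on $x$. For $u\in Q(T)$, let $Q(T,u)$ be the set of those probed before $u$. Let $d(u):=\Pr_{T\sim\mu}[u\in Q(T)]$. When $d(u)>0$, the *level* of $u$ is $a(u):=\lceil\lg(1/d(u))\rceil$. Given $\beta$, write

$$B:=\{u:a(u)\le\beta\},\qquad Q'(T):=Q(T)\setminus B.$$

The separator lemma says that for a suitable $\beta$ the set $B$ is small and the sets $Q'(T)$ rarely overlap.

**Lemma 2.4** (Separator). *There are $\beta\in[\Lambda]$ and a set $\mathcal G$ of trees with $\mu(\mathcal G)\ge1-\epsilon$ such that:*

1. *$\sum_{u\in B}(\beta-a(u)+1)^2\le\epsilon2^\beta$. In particular $|B|\le\epsilon2^\beta$.*
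2. *If $T\in\mathcal G$, then among any $s\ge1$ cells of $Q(T)\cap B$ there is one with $\beta-a(u)>s\Delta$.*
3. *If $T\in\mathcal G$, then $\sum_{T'}\mu(T')\,m\,p^{-m}\le4\epsilon^2/\lambda$, where $m=m(T,T'):=|Q'(T)\cap Q(T')|$.*

Fix such $\beta$ and $\mathcal G$. Suppose that for each $H\subseteq B$ we have a set $\mathcal E_H$ of trees. A sequence $\sigma=(T_1,\ldots,T_\lambda)$ is *admissible* if:

- every $T_t$ is in $\mathcal G$ and accepts $x$;
- the sets $Q'(T_1),\ldots,Q'(T_\lambda)$ are pairwise disjoint;
- $T_t\notin\mathcal E_{H_t}$ for every $t$, where $H_t:=B\cap\bigcup_{t'<t}Q(T_{t'})$.

The *honest outcome* of $\sigma$ is the outcome of Experiment $\beta$ in which these trees are drawn, every probed cell in $B$ is guessed correctly, and every other probed cell is read. Its probability is $2^{-\mathrm{cost}(\sigma)}\prod_t\mu(T_t)$, where

$$\mathrm{cost}(\sigma):=\sum_{u\text{ guessed}}\lg\frac{|\Sigma|}{\eta_u}+\sum_{u\text{ read}}\lg\frac1{1-\eta_u}\ \ge0.$$

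The cost depends on $P'$ but not on $P$. The next lemma bounds it.

**Lemma 2.5** (Cheap guesses). *There are sets $\mathcal E_H$, not depending on $P$ or $P'$, such that $\mu(\mathcal E_H)\le\epsilon$ for every $H\subseteq B$, and $\mathbb E_{P'}[\mathrm{cost}(\sigma)]\le4\epsilon^2\lambda$ for every admissible $\sigma$.*

The last lemma says that the sample $P$ contains enough admissible sequences. Define the *weights*

$$w(T):=\mu(T)\,p^{-|Q'(T)|}\,\mathbf 1[Q'(T)\subseteq P],\qquad w(\sigma):=\prod_tw(T_t).$$

The weight of a set is the sum of the weights of its elements.

**Lemma 2.6** (Disjoint runs). *With probability at least $0.999$ over $P$, the admissible sequences have total weight at least $0.6^\lambda$.*

## 2.1 Proof of lower bound

We first prove Theorem 2.2.

*Rejecting:* Suppose $x$ is robustly rejected. The experiment does not depend on $P$, and the product in the definition of $Z_\beta$ has mean 1 over $P$. So $\mathbb E[Z_\beta]\le0.4^{\lambda_\beta}$ by Lemma 2.3. By Markov's inequality the procedure accepts with probability at most $\sum_{\beta\ge1}0.8^{\lambda_\beta}$. This is less than $0.01$ because $\lambda_\beta\ge10^4\cdot2^\beta$.

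*Accepting:* Suppose $Acc(x)\ge2/3$. Take $\beta$ from Lemma 2.4 and the sets $\mathcal E_H$ from Lemma 2.5. The honest outcome of an admissible sequence is a success, since $|B|\le2^\beta$. The cells it reads form the disjoint union of the sets $Q'(T_t)$. Therefore

$$Z_\beta\ge\sum_{\sigma\text{ admissible}}w(\sigma)\,2^{-\mathrm{cost}(\sigma)}.$$

Fix a $P$ for which the conclusion of Lemma 2.6 holds. Let $\bar c$ be the average of $\mathrm{cost}(\sigma)$ over admissible $\sigma$, weighted by $w(\sigma)$. By Lemma 2.5 and Markov's inequality, $\bar c\le0.01\lambda$ except with probability $400\epsilon^2$ over $P'$. In that case convexity gives

$$Z_\beta\ge0.6^\lambda\cdot2^{-\bar c}\ge(0.6\cdot2^{-0.01})^\lambda>2^{-\lambda}.$$

The total failure probability is at most $0.001+400\epsilon^2<0.01$. This proves Theorem 2.2.

*Predicting the message:* For $i\in[k]$, consider the algorithm that accepts when $Dec(i)$ outputs 1. If $z_i=1$, it accepts $Enc(z)$ with probability at least $2/3$. If $z_i=0$, then $Enc(z)$ is robustly rejected. The rate $p$ does not depend on $i$, so we can apply Theorem 2.2 to all $k$ algorithms with the same samples.

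Let $z$ be uniform, and let $Y$ be the restriction of $Enc(z)$ to $P\cup P'$. Each $z_i$ is predicted from $(P,P',Y)$ with probability at least $0.99$. By Fano's inequality, $H(z_i\mid P,P',Y)\le0.09$. Hence

$$k=H(z\mid P,P')\le H(Y\mid P,P')+\sum_iH(z_i\mid P,P',Y)\le2png+0.09k.$$

So $k\le3png$, and (4) gives Theorem 1.1. $\square$

# 3 Lemmas

We now prove the four lemmas, keeping the notation of §2.

**Lemma 2.3** (Rejection). (Restated.) *If $x$ is robustly rejected then, for every $\beta$ and $P'$, Experiment $\beta$ succeeds with probability at most $0.4^\lambda$.*

*Proof.* Condition on everything before the $t$-th run, and suppose at most $2^\beta\le r$ cells have been guessed. Let $y$ be $x$ with the guessed values substituted. If the $t$-th run accepts without making a new guess, then its tree accepts $y$. That tree is independent of the past, so this has probability at most $Acc(y)\le1/3$.

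In a successful experiment, at most $2^\beta\le\epsilon\lambda$ runs make a new guess. There are at most $2^{h(\epsilon)\lambda}$ choices for the set of these runs, where $h$ is the binary entropy. Thus the success probability is at most

$$2^{h(\epsilon)\lambda}\cdot3^{-(1-\epsilon)\lambda}\le0.4^\lambda.\qquad\square$$

**Lemma 2.4** (Separator). (Restated.) *There are $\beta\in[\Lambda]$ and $\mathcal G$ with $\mu(\mathcal G)\ge1-\epsilon$ that satisfy Items 1–3.*

*Proof.* Call an integer $\beta$ *bad* for $T$ if, for some $j\ge1$, at least $j$ cells $u\in Q(T)$ have $|a(u)-\beta|\le j\Delta$. Necessarily $j\le q$.

We claim that at most $5q\Delta$ integers are bad for any one tree. Pick a bad $\beta$ with the largest $j$, discard all bad integers within distance $2j\Delta$ of it, and repeat on those that remain. The intervals $[\beta-j\Delta,\beta+j\Delta]$ that we pick are disjoint, and each contains the levels of at least $j$ cells of $Q(T)$. So the chosen values of $j$ sum to at most $q$. Each step discards at most $4j\Delta+1\le5j\Delta$ integers, and the claim follows.

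Next, since $2^{-a(u)}\le d(u)$ and $\sum_ud(u)\le q$,

$$\sum_{\beta\in[\Lambda]}2^{-\beta}\sum_{u:a(u)\le\beta}(\beta-a(u)+1)^2\le\sum_u2^{-a(u)}\sum_{i\ge0}(i+1)^22^{-i}\le12q.$$

Averaging over $\beta\in[\Lambda]$, there is a $\beta$ for which

$$\Pr_T[\beta\text{ is bad for }T]+2^{-\beta}\sum_{u\in B}(\beta-a(u)+1)^2\le\frac{5q\Delta+12q}{\Lambda}\le\epsilon.$$

Let $\mathcal G$ be the set of trees for which this $\beta$ is not bad. Then $\mu(\mathcal G)\ge1-\epsilon$ and Item 1 holds. Item 2 is the definition of "not bad" with $j=s$.

For Item 3, fix $T\in\mathcal G$ and list $Q'(T)$ as $u_1,u_2,\ldots$ in order of non-decreasing level. We have $a(u_j)\ge\beta+j\Delta+1$, since otherwise $u_1,\ldots,u_j$ would make $\beta$ bad. Hence

$$d(u_j)\le2^{1-a(u_j)}\le2^{-\beta-j\Delta}.$$

If $m(T,T')\ge1$ and $j$ is the largest index with $u_j\in Q(T')$, then $m\le j$. Writing $\theta:=2^{-\Delta}/p=\epsilon^3/g$, we get

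$$\sum_{T'}\mu(T')\,m\,p^{-m}\le\sum_jd(u_j)\,j\,p^{-j}\le2^{-\beta}\sum_{j\ge1}j\theta^j\le\frac{2\epsilon^3}{g2^\beta}\le\frac{4\epsilon^2}{\lambda},$$

where the last step is (5). $\square$

**Lemma 2.5** (Cheap guesses). (Restated.) *There are sets $\mathcal E_H$, not depending on $P$ or $P'$, such that $\mu(\mathcal E_H)\le\epsilon$ for every $H\subseteq B$, and $\mathbb E_{P'}[\mathrm{cost}(\sigma)]\le4\epsilon^2\lambda$ for every admissible $\sigma$.*

*Proof.* For $H\subseteq B$, a cell $u$, and $W\subseteq[n]$, let

$$D_H(u;W):=\sum_{T:\,u\in Q(T)}\mu(T)\,p^{-|Q(T,u)\setminus H|}\,\mathbf 1[Q(T,u)\setminus H\subseteq W].$$

*Planting:* The quantity $D_H(u;W)$ depends on $W$ only through $W\setminus H$. The set $(P'\cup Q(T,u))\setminus H$ is distributed as $P'\setminus H$ conditioned on containing $Q(T,u)\setminus H$. That event has probability $p^{|Q(T,u)\setminus H|}$. Therefore

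$$\sum_{T:\,u\in Q(T)}\mu(T)\,\mathbb E_{P'}\left[\frac1{D_H(u;P'\cup Q(T,u))}\right]=\Pr_{P'}[D_H(u;P')>0]\le1.\qquad(6)$$

Define

$$\rho_H(T):=\sum_{u\in(Q(T)\cap B)\setminus H}\mathbb E_{P'}\left[\frac{2^{-\beta}}{D_H(u;P'\cup Q(T,u))}\right],\qquad\mathcal E_H:=\{T:\rho_H(T)>1\}.$$

By (6) and Item 1 of Lemma 2.4, $\sum_T\mu(T)\rho_H(T)\le|B|2^{-\beta}\le\epsilon$. So $\mu(\mathcal E_H)\le\epsilon$.

Now fix an admissible sequence, and consider the $t$-th run of its honest outcome. Write $T:=T_t$ and $H:=H_t$. All values agree with $x$. When this run first probes $u$, we have $V=Q(T,u)$ and $G=H\cup(V\cap B)$.

*Cells that are read:* These are the cells of $Q'(T)$. For such a cell $u$, since $V\setminus G\subseteq Q'(T)$,

$$\mathbb E_{P'}[\hat d(u)]=\sum_{T':\,u\in Q(T')}\mu(T')\,p^{-|Q(T',u)\cap(V\setminus G)|}\le\sum_{T':\,u\in Q(T')}\mu(T')\,p^{-m(T,T')}.$$

Summing over $u\in Q'(T)$ counts each $T'$ exactly $m(T,T')$ times. By Item 3 of Lemma 2.4, the sum is at most $4\epsilon^2/\lambda$. Also $\lg(1/(1-\eta))\le2\eta$ for $0\le\eta\le1/2$. Using (5), the expected cost of these cells is at most

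$$2\cdot2^\beta\cdot4\epsilon^2/\lambda\le8\epsilon^3.$$

*Cells that are guessed:* These form the set $N_t:=(Q(T)\cap B)\setminus H$. Suppose $s:=|N_t|\ge1$, and let $u\in N_t$. We have $G\cup V=H\cup V$ and $|G\setminus H|\le s$, so

$$\hat d(u)\ge p^s\cdot D_H(u;P'\cup V).$$

Using $\lg(1/p)\le\Delta$ and $\lg y\le y$,

$$\lg\frac{|\Sigma|}{\eta_u}\le g+1+s\Delta+\frac{2^{-\beta}}{D_H(u;P'\cup V)}.$$

Since $T\notin\mathcal E_H$, the expected cost of all of $N_t$ is at most $s(g+1)+s^2\Delta+1$. By Item 2 of Lemma 2.4, some $u\in N_t$ has $(\beta-a(u))^2>(s\Delta)^2\ge s^2\Delta$. So this cost is at most

$$\sum_{u\in N_t}\big(3g+(\beta-a(u))^2\big)\le3g\sum_{u\in N_t}(\beta-a(u)+1)^2.$$

The sets $N_t$ are disjoint subsets of $B$. Summing over the runs, and using Item 1 and (5),

$$\mathbb E_{P'}[\mathrm{cost}(\sigma)]\le8\epsilon^3\lambda+3g\epsilon2^\beta\le(8\epsilon^3+3\epsilon^2)\lambda\le4\epsilon^2\lambda.\qquad\square$$

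**Lemma 2.6** (Disjoint runs). (Restated.) *With probability at least $0.999$ over $P$, the admissible sequences have total weight at least $0.6^\lambda$.*

*Proof.* Let $\mathcal G_1$ be the set of trees in $\mathcal G$ that accept $x$, so that $\mu(\mathcal G_1)\ge2/3-\epsilon$. Say that $T$ and $T'$ *meet* if $Q'(T)\cap Q'(T')\ne\emptyset$. We allow $T=T'$ here. Let $\ell(T)$ be the weight of the trees in $\mathcal G_1$ that meet $T$.

We have $\mathbb E[w(T)]=\mu(T)$ and $\mathbb E[w(T)w(T')]=\mu(T)\mu(T')p^{-m(T,T')}$. By Item 3 of Lemma 2.4,

$$\mathbb E\sum_{T\in\mathcal G_1}w(T)\ell(T)\le4\epsilon^2/\lambda.\qquad(7)$$

We exclude three unlikely events.

*Too little weight:* Trees that do not meet have independent weights, so (7) bounds the variance of $w(\mathcal G_1)$. By Chebyshev's inequality, $w(\mathcal G_1)\ge2/3-\epsilon-0.01$ except with probability $4\cdot10^{-4}$.

*Too much overlap:* Let $\mathcal G_2:=\{T\in\mathcal G_1:\ell(T)\le0.01/\lambda\}$. By (7), the expected weight of $\mathcal G_1\setminus\mathcal G_2$ is at most $400\epsilon^2$. So this weight is at most $0.01$ except with probability $4\cdot10^{-4}$. The definition of $\mathcal G_2$ also gives the following, for every $P$:

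$$\text{the trees of }\mathcal G_1\text{ that meet one of at most }\lambda\text{ given trees of }\mathcal G_2\text{ have weight at most }0.01.\qquad(8)$$

*Too many costly trees:* Fix $H\subseteq B$. Let $X_H$ be the total weight of the sequences of $\lambda$ trees from $\mathcal E_H$ in which no two entries meet. By independence,

$$\mathbb E[X_H]\le\mu(\mathcal E_H)^\lambda\le\epsilon^\lambda.$$

If $w(\mathcal E_H\cap\mathcal G_2)>0.02$, then choosing the entries one at a time and using (8) shows that $X_H\ge0.01^\lambda$. This has probability at most $(100\epsilon)^\lambda$. There are $2^{|B|}\le2^\lambda$ choices of $H$. So, except with probability $(200\epsilon)^\lambda\le10^{-4}$, we have $w(\mathcal E_H\cap\mathcal G_2)\le0.02$ for all $H$ simultaneously.

Suppose none of the three events occurs, and build a sequence one tree at a time. Given $T_1,\ldots,T_{t-1}\in\mathcal G_2$, the trees in $\mathcal G_2\setminus\mathcal E_{H_t}$ that meet none of them have weight at least

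$$2/3-\epsilon-0.01-0.01-0.02-0.01\ge0.6.$$

Every sequence built in this way is admissible, and their total weight is at least $0.6^\lambda$. $\square$

# 4 Testing from samples

**Definition 4.1** (Tester). *A tester for $\Pi\subseteq\Sigma^n$ and distance $r$ accepts every $x\in\Pi$, and rejects every $x$ at Hamming distance more than $r$ from $\Pi$, each with probability at least $2/3$. It is sample-based with rate $\tau$ if it sees only a $\tau$-sample and the values of $x$ on it.*

**Theorem 1.2** (Testing from samples). (Restated.) *If $\Pi\subseteq\Sigma^n$ has a $q$-probe tester for distance $r\ge1$, then it has a sample-based tester for distance $2r$ with rate at most $A\cdot r^{-c/q}\cdot\lg|\Sigma|$.*

## 4.1 Proof of Theorem 1.2

Apply Theorem 2.2 to the given tester. Members of $\Pi$ have $Acc(x)\ge2/3$. If $x$ is at distance more than $2r$ from $\Pi$, then every $y$ within distance $r$ of $x$ is at distance more than $r$ from $\Pi$. So $x$ is robustly rejected.

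The union $P\cup P'$ is a sample of rate $2p-p^2$. Given the union, the tester can draw $(P,P')$ from the correct conditional distribution on its own. The bound on the rate is (4). $\square$

**Tightness:** The following standard example shows that the exponent is optimal up to a constant factor. Split $n$ bits into blocks of length $b$, let $\Pi$ say that every block has even parity, and let $r:=n/(4b)$. Checking four random blocks is a tester for distance $r$ with $q=4b$ probes.

Strings in which every block is odd are at distance $4r$ from $\Pi$. A uniform such string looks the same as a uniform member of $\Pi$ unless a whole block is sampled. At rate $\tau$ this happens with probability at most $n\tau^b$. Hence a sample-based tester needs $\tau\ge(3n)^{-4/q}$.

# 5 Open problems

For codes of constant rate, the best construction we know of uses $(\lg n)^{2+o(1)}$ probes [KM24, CY24], so a roughly quadratic gap remains. A lower bound of $\omega(\lg n)$ would apply to ordinary locally decodable codes too, and so seems to need a different idea.

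We have made no attempt to optimize $c$, and it would be interesting to determine the right constant in the exponent. Finally, our simulation uses few samples but evaluates an exponentially large sum. We do not know whether it can be made efficient.
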